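\documentclass[oneside,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ex}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Ng}{\mathcal{N}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jj}{\mathrm{j}}

\begin{document}

\title[Killing tensors which are not finitely generated]{A construction of Riemannian manifolds whose Killing tensors are not finitely generated}
\author{Claude}
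\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Hilbert's fourteenth problem is considered for geodesic flows: is the algebra of Killing tensors of a Riemannian manifold finitely generated? The answer is shown to be negative. Counterexamples are given among simply connected naturally reductive spaces, among left invariant metrics on compact simple Lie groups, and among analytic metrics on spheres arbitrarily close to the round one. On a closed nilmanifold finite generation fails even when Poisson brackets are allowed, and it also fails for the differential operators which commute with the Laplacian.
\end{abstract}

\tableofcontents

\section{Introduction}
Killing tensors are the first integrals of a geodesic flow which are polynomial in the momenta. They form a graded algebra $\K(M)$, the ring of invariants of the flow, and each of its graded pieces is finite dimensional. The analogue of Hilbert's fourteenth problem asks whether $\K(M)$ is finitely generated. In other words, is every Killing tensor of sufficiently high degree a sum of products of Killing tensors of lower degree? Finitely generated algebras of integrals are also the usual framework in the theory of superintegrable systems, see \cite{MPW}.

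For a generic metric $\K(M)$ is generated by the Hamiltonian \cite{KM}, and for a round sphere it is generated by the Killing vector fields \cite{Takeuchi,Thompson}. In \cite{BMMT} it was asked whether the latter holds for all symmetric spaces. Matveev and Nikolayevsky \cite{MN1} showed that quadratic generators can be necessary, and del Barco and Moroianu \cite{dBM} had found the same on 2-step nilmanifolds. Generators of any prescribed degree occur for Kiyohara's metrics on $S^2$ \cite{Kiyohara}, but there the metric depends on the degree. To our knowledge no single Riemannian metric was known to require generators of unbounded degree.

We show that such metrics exist, even in very restricted classes. The algebra $\K(M)$ is not finitely generated for
\begin{itemize}
\item left invariant metrics on $Spin(q)$, $q\geq 51$, arbitrarily close to a bi-invariant metric (Theorem \ref{thm:group});
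\item analytic metrics on every sphere of dimension at least $50$, arbitrarily close to the round metric (Theorem \ref{thm:sphere});
\item a closed 2-step nilmanifold of dimension $40$. Here $\K(M)$ is not finitely generated as a Poisson algebra either, nor is the commutant of the Laplacian finitely generated (Theorem \ref{thm:nil});
\item simply connected naturally reductive spaces of dimension $42$ (Theorem \ref{thm:nr}).
\end{itemize}

The geometric idea comes from Storm's construction of naturally reductive spaces \cite{Storm}, which generalizes Gordon's construction of naturally reductive nilmanifolds \cite{Gordon}. Storm enlarges a base space by one commuting direction for each element of a basis of a Lie algebra of infinitesimal symmetries. The momenta $Z$ of the new directions are conserved, and they select the symmetry by which the motion in the base is twisted. A single geodesic flow thus contains a whole linear family of flows, and a Killing tensor is a family of integrals which is \emph{polynomial in $Z$}. We use the momenta $Z$ as half of the variables in Nagata's counterexample to Hilbert's problem \cite{Nagata}.

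Nagata's example has been transplanted before: it gives a nilpotent Lie algebra whose enveloping algebra has an infinitely generated centre, see \cite[4.9.20]{Dixmier}. However, an infinitely generated subalgebra of $\K(M)$ would prove nothing. We have to control all Killing tensors, and we do this by obtaining Nagata's ring as a quotient.

In Section \ref{sec:prelim} we recall the facts we need about Killing tensors and about Nagata's ring. In Section \ref{sec:construction} we define a linear family of rotations and compute its polynomial invariants. In Section \ref{sec:further} we determine the resulting quotients of algebras of Killing tensors for three types of base spaces.

\section{Preliminaries}\label{sec:prelim}
Let $(M,g)$ be a connected Riemannian manifold and let $H=\frac12|p|^2$ be its Hamiltonian on $T^*M$. A vector field $X$ defines the function $\hat X(p)=p(X)$. We normalize the Poisson bracket by $\{\hat X,\hat Y\}=\widehat{[X,Y]}$, so $\{H,f\}$ is the derivative of $f$ along the geodesic flow. A \emph{Killing tensor} of degree $d$ is a smooth function $f$ on $T^*M$ which is a homogeneous polynomial of degree $d$ on every fibre and satisfies $\{H,f\}=0$. We allow complex values, which does not affect finite generation. The space $\K_d(M)$ of these functions is finite dimensional (see \cite{Thompson,KM}), and $\K(M):=\bigoplus_d\K_d(M)$.

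\begin{lem}\label{lem:quotient}
Let a compact group $G$ act on $M$ by isometries. If $\K(M)^G$ has a quotient algebra which is not finitely generated, then $\K(M)$ is not finitely generated.
\end{lem}
\begin{proof}
If $\K(M)$ is finitely generated, then so is $\K(M)^G$ by Hilbert's finiteness theorem, and so are its quotients.
\end{proof}

\begin{lem}\label{lem:unipotent}
Let $N$ be a connected nilpotent Lie group. Let $T$ be a torus of automorphisms of $N$ which fixes no non-zero linear form on $\n/[\n,\n]$. Then $N$ acts unipotently in every finite dimensional representation of $N\rtimes T$.
\end{lem}
\begin{proof}
The weights of $\n$ are finitely many complex linear forms on $\n/[\n,\n]$. They are permuted, and hence fixed, by the connected group $T$. So they vanish.
\end{proof}

For $t,Z\in\C^n$ we write $t*Z:=(t_1Z_1,\dots,t_nZ_n)$. \emph{Nagata's ring} of a linear subspace $C\subset\R^n$ is
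\[
\Ng:=\{f\in\C[Z_1,\dots,Z_n,b_1,\dots,b_n]\ :\ f(Z,b+t*Z)=f(Z,b)\ \text{for all } t\in C\}.
\]
Throughout the paper we take
\begin{equation}\label{eq:C}
n=9,\qquad a_i:=(1,i,i^3)\in\R^3,\qquad C:=\Big\{t\in\R^9:\sum_{i=1}^9t_ia_i=0\Big\},\qquad k:=\dim C=6,
\end{equation}
and we fix a basis $t^1,\dots,t^k$ of $C$ with integer entries. Any eight of the $a_i$ span $\R^3$, so no coordinate vanishes identically on $C$. The following version of Nagata's theorem is due to Steinberg. We include the short proof.

\begin{theorem}[\cite{Nagata,Steinberg}]\label{thm:nagata}
The algebra $\Ng$ is not finitely generated.
\end{theorem}
\begin{proof}
The algebra $\Ng$ is graded by the degree $e$ in $b$ and by the degrees $d_i$ in the pairs $(Z_i,b_i)$. Suppose it is finitely generated. Then so is the subalgebra $\Ng'$ where $d_1=\dots=d_9=:d$, because this is the ring of invariants of a torus. An element of $\Ng'$ of bidegree $(e,d)$ has the form
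\begin{equation}\label{eq:form}
(Z_1\cdots Z_9)^d\,F\Big(\sum_i a_i\,b_i/Z_i\Big),
\end{equation}
where $F(X_0,X_1,X_2)$ is a form of degree $e$. The expression \eqref{eq:form} is a polynomial exactly when $F$ has multiplicity at least $m:=e-d$ at all points $[a_i]\in\mathbb P^2$. Let $W_{e,m}$ be the space of such forms, so that $\Ng'\cong\bigoplus W_{e,m}$. The irreducible cubic $h=X_1^3-X_0^2X_2$ has multiplicity one at the nine points.

We claim that $W_{e,m}=0$ for $e<3m$ and that $W_{3m,m}=\C h^m$ for $m\geq0$. This is clear for $m\leq 0$. Let $m\geq1$, $e\leq 3m$ and $F\in W_{e,m}$. The polynomial $F(1,s,s^3)$ has degree at most $3e\leq 9m$ and contains no term $s^{3e-1}$. It is divisible by $\prod_i(s-i)^m=s^{9m}-45m\,s^{9m-1}+\cdots$, so it vanishes. Hence $h$ divides $F$ and $F/h\in W_{e-3,m-1}$. The claim follows by induction.

Thus $e-3m$ is a non-negative grading of $\Ng'$ whose part of degree zero is $\C[h]$. Its part of degree one is then a finitely generated $\C[h]$-module, so $\dim W_{3m+1,m}$ is bounded. This contradicts
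\[
\dim W_{3m+1,m}\geq\binom{3m+3}{2}-9\binom{m+1}{2}=3m+3. \qedhere
\]
\end{proof}

\section{The construction}\label{sec:construction}
Let $K_1,\dots,K_l$ be Killing vector fields on a base space $(M_0,g_0)$. On $M_0\times\R^l$ consider the metric
\begin{equation}\label{eq:extension}
g=g_0+\sum_a(dz_a-K_a^\flat)^2 .
\end{equation}
Storm's extensions of $\R^n$, and his extensions of a semisimple base by invariant vector fields, have this form. There the $K_a$ come from an orthonormal basis of a Lie algebra with an invariant metric. Let $Z_a$ be the momentum of $z_a$ and put $K_Z:=\sum_aZ_aK_a$. The Hamiltonian of \eqref{eq:extension} is
\begin{equation}\label{eq:hamiltonian}
H=H_0+\sum_aZ_a\hat K_a+\tfrac12\big(|K_Z|^2+|Z|^2\big).
\end{equation}
The $Z_a$ are conserved, and the middle term moves the base along $K_Z$. This does not require the $K_a$ to span a Lie algebra, which allows us to make the following choice.

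\begin{defn}\label{def:S}
Put $l:=n+1=10$ and $r:=n+k=15$. For $Z=(Z_0,Z_1,\dots,Z_n)$ let $A_Z$ be the $n\times k$ matrix with entries $t^j_iZ_i$, and let
\[
S_Z=\sum_{a=0}^nZ_aS_a:=\begin{pmatrix}0&A_Z\\ A_Z^{T}&Z_0I_k\end{pmatrix}.
\]
The $S_a$ are real symmetric matrices, so the $\ii S_a$ are infinitesimal rotations of $\C^r$. We write $u=(b,b')\in\C^n\oplus\C^k$ and define a derivation of the polynomial ring $\C[Z,u]$ by
\[
Df:=\sum_{\alpha,\beta=1}^r(S_Z)_{\alpha\beta}\,u_\beta\,\frac{\partial f}{\partial u_\alpha}.
\]
\end{defn}

The block $Z_0I_k$ is there to destroy all resonances between the non-zero eigenvalues.

\begin{prop}\label{prop:kernel}
We have $\ker D=\Ng[Z_0]$. Moreover every $f\in\ker D$ satisfies
\begin{equation}\label{eq:central}
\sum_\alpha(S_Z)_{\alpha\beta}\frac{\partial f}{\partial u_\alpha}=0\qquad\text{for all }\beta.
\end{equation}
\end{prop}
\begin{proof}
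An element of $\Ng[Z_0]$ does not depend on $b'$, and its derivatives along the columns $t^j*Z$ of $A_Z$ vanish. So it satisfies \eqref{eq:central} and lies in $\ker D$.

Conversely let $Df=0$, and let $e$ be the degree of $f$ in $u$. Take $Z$ real with $Z_1\cdots Z_n\neq0$. Then $A_Z$ has rank $k$, with singular values $\sigma_1,\dots,\sigma_k>0$. The image of $S_Z$ is $\operatorname{im}A_Z\oplus\C^k$ and its non-zero eigenvalues are
\[
\lambda_j^\pm=\tfrac12\Big(Z_0\pm\sqrt{Z_0^2+4\sigma_j^2}\Big).
\]
Suppose that $Z_0>0$ and $Z_0^2>e\max_j\sigma_j^2$. Then $\lambda_j^+>Z_0$ and $-\sigma_j^2/Z_0<\lambda_j^-<0$. Hence no non-empty sum of at most $e$ of these numbers, with repetitions allowed, is zero.

In coordinates which diagonalize $S_Z$ every monomial is an eigenvector of $D$, and its eigenvalue is the corresponding sum. It follows that $f(Z,\cdot)$ only involves the coordinates with eigenvalue zero. So it is invariant under translations by $\operatorname{im}A_Z\oplus\C^k$. This holds for a non-empty open set of real $Z$. Therefore $\partial f/\partial b'$ and the derivatives of $f$ along the $t^j*Z$ vanish identically, which means $f\in\Ng[Z_0]$.
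\end{proof}

To obtain simply connected compact examples we replace the translations $\partial/\partial z_a$ by commuting rotations. Metrics twisted in this way were used by Schueth \cite{Schueth1,Schueth2} to construct isospectral manifolds.

\begin{defn}\label{def:Q}
Let $q\geq 1+2r+2l=51$ and decompose orthogonally
\[
\R^q=\R e\oplus\C^r\oplus\C^l\oplus\R^{q-51},\qquad |e|=1.
\]
For $a=0,\dots,n$ let $K_a\in\so(q)$ act by $\ii S_a$ on $\C^r$, and let $L_a\in\so(q)$ multiply the $a$-th coordinate of $\C^l$ by $\ii$. Both are zero on the remaining summands and coordinates. We identify $\so(q)^*$ with $\Lambda^2\R^q$, so that $K\in\so(q)$ gives the linear function $\hat K(x\wedge p)=\langle Kx,p\rangle$. Put
\[
Q:=\sum_a\hat L_a\hat K_a .
\]
Let $\delta$ be the derivation of the polynomial ring of $\Lambda^2\C^q$ defined by the Hamiltonian vector field of $Q$,
\begin{equation}\label{eq:field}
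\xi\longmapsto\sum_a\big(\hat L_a(\xi)K_a+\hat K_a(\xi)L_a\big)\cdot\xi .
\end{equation}
\end{defn}

The function $Q$ is the middle term of \eqref{eq:hamiltonian}. Note that each $L_a$ commutes with all $L_b$ and all $K_b$.

\begin{prop}\label{prop:transfer}
There are a polynomial map $\iota:\C^l\times\C^r\to\Lambda^2\C^q$ with values in the decomposable bivectors and a linear map $\varpi:\Lambda^2\C^q\to\C^l\times\C^r$ such that
\[
\varpi\circ\iota=\mathrm{id},\qquad \iota^*\delta=\ii D\,\iota^*,\qquad \delta\,\varpi^*=\ii\,\varpi^*D .
\]
\end{prop}
\begin{proof}
We extend the inner product complex bilinearly to $\C^q$. In the complexification of the summand $\C^r$ let $U$ be the $\ii$-eigenspace of the complex structure. We identify $U$ with $\C^r$, so that $K_a$ acts on it by $\ii S_a$. Let $\mathrm{pr}_U$ be the projection along the conjugate eigenspace and the other summands. Choose eigenvectors $f_a^\pm$ of $L_a$ for $\pm\ii$ with $\langle L_af_a^+,f_a^-\rangle=1$. Define
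\[
\iota(Z,u):=x\wedge p,\qquad x:=e+\sum_af_a^+,\qquad p:=u+\sum_aZ_af_a^-,
\]
and
\[
\varpi(\xi):=\big(\hat L_0(\xi),\dots,\hat L_n(\xi),\ \mathrm{pr}_U(e\lrcorner\,\xi)\big).
\]
We have $\hat L_a(x\wedge p)=Z_a$ and $e\lrcorner(x\wedge p)=p$, so $\varpi\circ\iota=\mathrm{id}$.

Since $K_ax=0$ we also have $\hat K_a(x\wedge p)=0$. The value of \eqref{eq:field} at $\iota(Z,u)$ is therefore $x\wedge\ii S_Zu$. This is the image under $d\iota$ of the vector $(0,\ii S_Zu)$, which proves the second identity.

Finally, the $K_a$ and $L_a$ annihilate $e$ and commute with the $L_b$. Moreover $\mathrm{pr}_UL_a=0$ and $\mathrm{pr}_UK_a=\ii S_a\mathrm{pr}_U$. Hence $\varpi$ maps the value of \eqref{eq:field} at any $\xi$ to $(0,\ii S_Zu)$, where $(Z,u)=\varpi(\xi)$. This is the third identity.
\end{proof}

Propositions \ref{prop:kernel} and \ref{prop:transfer} combine to the following.

\begin{theorem}\label{thm:centralizer}
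The homomorphism $\iota^*$ maps the Poisson centralizer $\ker\delta$ of $Q$ onto $\Ng[Z_0]$, and $\varpi^*$ is a right inverse.
\end{theorem}

Note that $\Ng[Z_0]$ has the quotient $\Ng$, so it is not finitely generated.

\section{Further investigation of the Killing tensors}\label{sec:further}
We now produce the metrics. In each case we construct a surjection onto $\Ng$ or $\Ng[Z_0]$, either from all Killing tensors or from those which are invariant under a compact group.

\subsection{Compact base space}
Let $G$ be a compact connected Lie group with Lie algebra $\so(q)$, $q\geq51$. Let $H_0$ be the Hamiltonian of a bi-invariant metric, and regard $Q$ as a left invariant function on $T^*G$. For small $\varepsilon$ the function $H_0+\varepsilon Q$ is the Hamiltonian of a left invariant Riemannian metric $g_\varepsilon$.

\begin{theorem}\label{thm:group}
For small $\varepsilon\neq0$ the algebra $\K(G,g_\varepsilon)$ is not finitely generated.
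\end{theorem}
\begin{proof}
The left invariant Killing tensors are the polynomials on $\so(q)^*$ which Poisson commute with $H_0+\varepsilon Q$. Since $H_0$ is a Casimir function, they form the algebra $\ker\delta$. Now apply Theorem \ref{thm:centralizer} and Lemma \ref{lem:quotient}.
\end{proof}

Next let $H_0$ be the Hamiltonian of the unit sphere $S^{q-1}$ and let $\mu(x,p)=x\wedge p$ be the moment map. For small $\varepsilon$ the function $H_0+\varepsilon\,Q\circ\mu$ is the Hamiltonian of an analytic Riemannian metric, which we again call $g_\varepsilon$. These metrics converge smoothly to the round metric $g_0$ as $\varepsilon\to0$. We use the theorem that every Killing tensor of $g_0$ has the form $f\circ\mu$ for a polynomial $f$ on $\so(q)^*$ \cite{Takeuchi,Thompson}.

\begin{lem}\label{lem:nonresonant}
For all but countably many small $\varepsilon$, every Killing tensor of $g_\varepsilon$ Poisson commutes with both $H_0$ and $Q\circ\mu$.
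\end{lem}
\begin{proof}
The Hamiltonian vector fields $X_0$ of $H_0$ and $X_1$ of $Q\circ\mu$ commute. They are tangent to the unit cotangent bundle $\Sigma$ of $g_0$ and preserve its Liouville measure. So $X_1$ is skew-symmetric on $C^\infty(\Sigma)\subset L^2(\Sigma)$. As $L^2(\Sigma)$ is separable, $X_1$ has only countably many eigenvalues. We exclude $\varepsilon=0$ and all $\varepsilon$ for which $-\ii j/\varepsilon$ is an eigenvalue for some integer $j\neq0$.

Let $F$ be a homogeneous Killing tensor of $g_\varepsilon$. The flow of $X_0$ on $\Sigma$ is $2\pi$-periodic, so $F|_\Sigma$ has smooth Fourier components $F_j$ with $X_0F_j=\ii jF_j$. Each of them is annihilated by $X_0+\varepsilon X_1$, whence $X_1F_j=-(\ii j/\varepsilon)F_j$. Thus $F_j=0$ for $j\neq0$, and $X_0F=X_1F=0$ on $\Sigma$. By homogeneity this holds on all of $T^*S^{q-1}$.
\end{proof}

\begin{theorem}\label{thm:sphere}
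Let $q\geq51$. For all but countably many small $\varepsilon$ the algebra $\K(S^{q-1},g_\varepsilon)$ is not finitely generated.
\end{theorem}
\begin{proof}
Take $\varepsilon$ as in Lemma \ref{lem:nonresonant}. Then $\K(S^{q-1},g_\varepsilon)$ consists of the functions $f\circ\mu$ with $(\delta f)\circ\mu=0$. A polynomial which vanishes on the image of $\mu$ vanishes on all real decomposable bivectors. Hence it vanishes on the complex ones as well, and is annihilated by $\iota^*$. So $f\circ\mu\mapsto\iota^*f$ is a well defined homomorphism. By Proposition \ref{prop:transfer} it takes values in $\ker D=\Ng[Z_0]$, and it maps $(\varpi^*\phi)\circ\mu$ to $\phi$ for every $\phi\in\ker D$. It is therefore surjective.
\end{proof}

\begin{ex}
All these Killing tensors are explicit. Take a ternary form $F$ of degree $3m+1$ with multiplicity at least $m$ at the nine points, and put $d=2m+1$ in \eqref{eq:form}. Substitute $\hat L_i$ for $Z_i$, and the first nine components of $\mathrm{pr}_U(e\lrcorner\,\mu)$ for the $b_i$. The result is a Killing tensor of degree $18m+9$ for every $g_\varepsilon$. For small $\varepsilon$ these metrics have positive curvature.
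\end{ex}

\subsection{Flat base space}
We apply \eqref{eq:extension} to $M_0=\C^r$ with the Killing fields $x\mapsto\frac{\ii}{2}S_ax$. The result is a left invariant metric on a simply connected 2-step nilpotent Lie group $N$ of dimension $2r+l=40$. Its Lie algebra $\n$ has an orthonormal basis $X_\alpha,Y_\alpha,Z_a$ in which the brackets not forced to vanish are
\[
[X_\alpha,Y_\beta]=\sum_a(S_a)_{\alpha\beta}Z_a=(S_Z)_{\alpha\beta};
\]
the $X_\alpha$ commute with each other, so do the $Y_\alpha$, and the $Z_a$ are central. The structure constants are integers, so $N$ has a cocompact lattice $\Gamma$ by Malcev's criterion \cite{Malcev}. Let $\mathcal D(M)$ denote the algebra of differential operators on $M$ which commute with the Laplacian $\Delta$.

\begin{lem}\label{lem:leftinv}
The elements of $\K(\Gamma\backslash N)$ and $\mathcal D(\Gamma\backslash N)$ lift to left invariant objects on $N$.
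\end{lem}
\begin{proof}
The principal symbol of an element of $\mathcal D(N)$ is a Killing tensor. So the elements of $\mathcal D(N)$ of bounded order form a finite dimensional space, as do the Killing tensors of bounded degree.

The $S_a$ are linearly independent, because no coordinate vanishes on $C$. Hence $\n/[\n,\n]=\C^r$. The unit complex scalars act on $N$ by isometric automorphisms, so $N$ acts unipotently on the above spaces by Lemma \ref{lem:unipotent}. A vector which is fixed by $\exp X\in\Gamma$ is then annihilated by $X$, and these $X$ span $\n$.
\end{proof}

\begin{theorem}\label{thm:nil}
Let $M=\Gamma\backslash N$.
\begin{enumerate}[label=\roman*)]
\item No finite subset of $\K(M)$ generates it under linear combinations, products and Poisson brackets.
\item The associative algebra $\mathcal D(M)$ is not finitely generated.
\end{enumerate}
\end{theorem}
\begin{proof}
Put $u_\alpha:=X_\alpha+\ii Y_\alpha$. Since $S_Z$ is symmetric we have
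\begin{equation}\label{eq:brackets}
[u_\alpha,u_\beta]=[\bar u_\alpha,\bar u_\beta]=0,\qquad [\bar u_\alpha,u_\beta]=2\ii\,(S_Z)_{\alpha\beta}.
\end{equation}
By \eqref{eq:central} the elements of $\ker D$ are central, both in the Poisson algebra $\C[Z,u,\bar u]$ of left invariant functions and in the enveloping algebra $\mathcal U$ of $\n\otimes\C$.

\emph{i)} By Lemma \ref{lem:leftinv}, $\K(M)$ is the centralizer of $H=\frac12\sum u_\alpha\bar u_\alpha+\frac12\sum Z_a^2$ in $\C[Z,u,\bar u]$. Let $I$ be the ideal generated by the $\bar u_\alpha$, and let $\rho$ be the projection onto $\C[Z,u]$ along $I$. From \eqref{eq:brackets} we get
\[
\{I,I\}\subset I,\qquad \{H,I\}\subset I,\qquad \{H,f\}=\ii Df\quad\text{for } f\in\C[Z,u].
\]
Hence $\rho$ maps $\K(M)$ onto $\ker D$. For $f,f'\in\K(M)$ the elements $\rho f$ and $\rho f'$ are central, so
\[
\{f,f'\}=\{f-\rho f,\,f'-\rho f'\}\in I .
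\]
Thus the homomorphism $\rho$ annihilates all brackets. A finite set of Poisson generators of $\K(M)$ would be mapped to a finite set of generators of $\Ng[Z_0]$, which is impossible.

\emph{ii)} By Lemma \ref{lem:leftinv}, $\mathcal D(M)$ is the centralizer in $\mathcal U$ of
\[
-\Delta=\sum_\alpha u_\alpha\bar u_\alpha+\sum_aZ_a^2+\ii\operatorname{tr}S_Z .
\]
Let $I$ now be the left ideal generated by the $\bar u_\alpha$. By the Poincar\'e--Birkhoff--Witt theorem $\mathcal U=\C[Z,u]\oplus I$, and we let $\rho$ be the projection onto the first summand. We have $[\Delta,I]\subset I$ and $[-\Delta,f]=2\ii Df$ for $f\in\C[Z,u]$. So $\rho$ maps $\mathcal D(M)$ onto $\ker D$. For $P,P'\in\mathcal D(M)$ the element $\rho P'$ is central, and modulo $I$ we obtain
\[
PP'\equiv P\,\rho(P')=\rho(P')\,P\equiv\rho(P')\rho(P).
\]
Therefore $\rho:\mathcal D(M)\to\Ng[Z_0]$ is a surjective homomorphism.
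\end{proof}

\subsection{Base space of mixed type}
So far the twisting Killing fields did not span a Lie algebra. We now show that counterexamples also occur among Storm's naturally reductive spaces themselves, even for an Abelian Lie algebra. The base space is
\[
M_0=(\R^2)^{n+1}\times(S^2)^k .
\]
In this subsection $i$ runs from $0$ to $n$, and we regard $C$ as a subspace of $\R^{n+1}$ by putting $t_0=0$.

Let $\jj$ be the rotation of $\R^2$ by a right angle. Let $N$ be the product of $n+1$ Heisenberg groups, with coordinates $(x_i,z_i)\in\R^2\times\R$ and left invariant forms $dx_i$ and $dz_i-\frac12\langle\jj x_i,dx_i\rangle$. On the $j$-th factor of $SU(2)^k$ let $\xi_j,Y_j,Y_j'$ be a left invariant frame, orthonormal for a bi-invariant metric, such that $\xi_j$ has period $2\pi$. Let $\eta_j,\sigma_j,\sigma_j'$ be the dual coframe. The group $\R^k$ acts freely and properly on $N\times SU(2)^k$ by
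\[
s\cdot(x,z,\gamma)=\Big(x,\ z+\sum_js_jt^j,\ \gamma\exp\big(-\textstyle\sum_js_j\xi_j\big)\Big).
\]
The quotient $M$ is diffeomorphic to $\R^{3(n+1)-k}\times SU(2)^k$. So it is simply connected, and its dimension is $42$. The forms
\[
\omega_i:=dz_i-\tfrac12\langle\jj x_i,dx_i\rangle+\sum_jt_i^j\eta_j
\]
descend to $M$. Every inner product $B$ on $\R^{n+1}$ gives a metric on $M$,
\[
g_B:=\sum_i|dx_i|^2+\sum_j(\sigma_j^2+\sigma_j'^2)+B(\omega,\omega),
\]
which is invariant under the transitive action of $N\times SU(2)^k$ from the left. These are extensions of mixed type in the sense of \cite[Section 4.3]{Storm}. The simplest spaces of this kind are the spaces $(SU(2)\times H^3)/\R$ of Kowalski and Vanhecke \cite{KV}.

\begin{lem}
The space $(M,g_B)$ is naturally reductive.
\end{lem}
\begin{proof}
Replace the $\omega_i$ by orthonormal linear combinations $\omega_a'$, with dual vertical vector fields $n_a$. Each $d\omega_a'$ is a constant linear combination of the area forms of the factors of $M_0$. The corresponding skew-symmetric endomorphisms $\varphi_a$ are parallel, commute with each other and preserve the curvature $R_0$ of $M_0$. Let a tilde denote horizontal lifts and let $\nabla^0$ be the Levi-Civita connection of $M_0$. Define a metric connection by
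\[
\nabla n_a=0,\qquad \nabla_{\tilde X}\tilde Y=\widetilde{\nabla^0_XY},\qquad \nabla_{n_a}\tilde Y=\widetilde{\varphi_aY}.
\]
Its torsion is the $3$-form $\sum_a\omega_a'\wedge d\omega_a'$ and its curvature is $R_0+\sum_ad\omega_a'\otimes\varphi_a$. This is Storm's infinitesimal model for an Abelian algebra, and both tensors are parallel. As $M$ is complete and simply connected, the theorem of Ambrose and Singer \cite{AS} gives the claim.
\end{proof}

A covector on $M$ is a covector $p$ on $N\times SU(2)^k$ which annihilates the $\R^k$-orbit. Let $u_i\in\R^2$ and $Z_i$ be its components in the left invariant frame of the $i$-th Heisenberg group, and let $w_j:=p(Y_j)^2+p(Y_j')^2$. With $B^*$ the dual inner product, regarded as a matrix, we have
\[
2H=\sum_i|u_i|^2+\langle B^*Z,Z\rangle+\sum_jw_j .
\]
The same formula defines an $\R^k$-invariant Hamiltonian on $T^*N\times T^*SU(2)^k$, and the geodesic flow of $M$ is its reduction. Hence $Z$ and $w$ are constant, and
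\begin{equation}\label{eq:motion}
\dot x_i=u_i,\qquad \dot u_i=Z_i\,\jj u_i,\qquad \dot z_i=(B^*Z)_i+\tfrac12\langle\jj x_i,u_i\rangle .
\end{equation}
We introduce the polynomials
\[
P_i:=u_i-Z_i\,\jj x_i,\qquad b_i:=\tfrac12\langle x_i,u_i\rangle,\qquad c_i:=\tfrac12|u_i|^2,\qquad \ell_i:=\langle\jj x_i,u_i\rangle-\tfrac12Z_i|x_i|^2 .
\]
They satisfy $|P_i|^2=2c_i-2Z_i\ell_i$. By \eqref{eq:motion} the $P_i$, $c_i$ and $\ell_i$ are conserved, and
\begin{equation}\label{eq:drift}
\frac{d}{dt}\Big(z_i+\frac{b_i}{Z_i}\Big)=(B^*Z)_i+\frac{c_i}{Z_i}.
\end{equation}
Let $\pi:\R^{n+1}\to\R^{n+1}/C$ be the projection. With componentwise division we put
\[
y:=\pi(z),\qquad \tilde y:=\pi(z+b/Z),\qquad V:=\pi(B^*Z+c/Z).
\]

The translations of $z$ by $C$ act on $M$ through a torus $T^k$. The rotations of the planes $\R^2$ give another torus $T^{n+1}$. Together with the left action of $SU(2)^k$ we obtain a compact group of isometries
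\[
G:=SU(2)^k\times T^k\times T^{n+1}.
\]

\begin{lem}\label{lem:invariant}
The functions $Z,b,c,\ell,w,y$ are algebraically independent. Every $f\in\K(M)^G$ lies both in $\C[Z,b,c,\ell,w,y]$ and in $\C[Z^{\pm1},c,\ell,w,\tilde y]$.
\end{lem}
\begin{proof}
For every fixed value of $Z_i$ the differentials of $b_i,c_i,\ell_i$ are linearly independent at the points with $x_i=0$ and $u_i\neq0$. This proves the first claim, and it shows that the independence persists after fixing the values of any of the $Z_i$.

Since $f$ is invariant under $SU(2)^k\times T^k$, it is a function of $x,y,u,Z,w$ which is polynomial in $u,Z,w$. By Lemma \ref{lem:unipotent}, applied to $N\rtimes T^{n+1}$, the group $N$ acts unipotently on each $\K_d(M)$. So $f$ is polynomial in $x$ and $y$ as well. Thus $f$ lies in $R:=\C[x,y,u,Z,w]$.

After inverting the $Z_i$ we can use $P,u,\tilde y,w$ as coordinates:
\[
R[Z^{-1}]=\C[Z^{\pm1},P,u,\tilde y,w].
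\]
Let $\Theta_i$ be the derivation which rotates $u_i$ and fixes the other coordinates, and let $\partial_V$ be the derivative with respect to $\tilde y$ in the direction $V$. By \eqref{eq:motion} and \eqref{eq:drift} the geodesic vector field is $\sum_iZ_i\Theta_i+\partial_V$. The derivation $\partial_V$ is locally nilpotent and commutes with the $\Theta_i$. The component $f_\nu$ of $f$ of weight $\nu\in\Z^{n+1}$ under the $\Theta_i$ satisfies
\[
\partial_Vf_\nu=-\ii\langle\nu,Z\rangle f_\nu .
\]
So a power of $\langle\nu,Z\rangle$ annihilates $f_\nu$, and $f_\nu=0$ for $\nu\neq0$. Hence $f$ is invariant under rotations of each $u_i$. The torus $T^{n+1}$ rotates $u_i$ and $P_i$ simultaneously and fixes $\tilde y$. Therefore $f$ is also invariant under rotations of each $P_i$. It depends on $u_i$ and $P_i$ only through $|u_i|^2$ and $|P_i|^2$, so $f\in\C[Z^{\pm1},c,\ell,w,\tilde y]$.

Put $R':=\C[Z,b,c,\ell,w,y]\subset R$. We have shown that $f\in R'[Z^{-1}]\cap R$. By the first paragraph the map $R'/Z_iR'\to R/Z_iR$ is injective for every $i$. In other words, if $f'\in R$ and $Z_if'\in R'$, then $f'\in R'$. Removing the denominators one at a time gives $f\in R'$.
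\end{proof}

\begin{theorem}\label{thm:nr}
For every inner product $B$, the algebra of Killing tensors of the simply connected naturally reductive space $(M,g_B)$ is not finitely generated.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:invariant} we can define a homomorphism
\[
\rho:\K(M)^G\to\C[Z_1,\dots,Z_n,b_1,\dots,b_n]
\]
by the substitution
\[
y=0,\quad \ell=0,\quad w=0,\quad Z_0=1,\quad b_0=0,\quad c_i=Z_i\big(\delta_{i0}-(B^*Z)_i\big).
\]
The same lemma shows that $\rho(f)$ depends on $b$ only through $\pi(b/Z)$. So $\rho(f)$ is invariant under $b\mapsto b+t*Z$ for $t\in C$, and $\rho$ takes values in $\Ng$.

To prove surjectivity put
\[
\beta_i:=Z_iz_i+b_i,\qquad \gamma_i:=c_i+Z_i(B^*Z)_i,\qquad \kappa_i:=\gamma_0\beta_i-\beta_0\gamma_i .
\]
By \eqref{eq:drift} we have $\dot\beta_i=\gamma_i$ and $\dot\gamma_i=0$. So the $\kappa_i$ are first integrals on $T^*N$ which are cubic in the momenta, and they are invariant under $T^{n+1}$. Translating $z$ by $t\in C$ changes $\kappa_i$ into $\kappa_i+\gamma_0t_iZ_i$. Hence for $\phi\in\Ng$ the function
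\[
f:=\phi(Z_1,\dots,Z_n,\kappa_1,\dots,\kappa_n)
\]
is invariant under these translations, and it defines an element of $\K(M)^G$. We may compute $\rho(f)$ at $z=0$. There the substitution gives $\gamma_0=1$, $\beta_0=0$ and $\kappa_i=b_i$, so $\rho(f)=\phi$. The result now follows from Theorem \ref{thm:nagata} and Lemma \ref{lem:quotient}.
\end{proof}

Killing tensors like the $\kappa_i$, which compare a drift in two factors of a product, are studied in \cite{MN2}. In our setting they are not defined on $M$ individually, and it is Nagata's invariants which select the polynomials in them that are.

\begin{ex}
The cubic $h$ from the proof of Theorem \ref{thm:nagata} gives the Killing tensor
\[
(Z_1\cdots Z_9)^2\,h\Big(\sum_{i=1}^9a_i\,\kappa_i/Z_i\Big)
\]
of degree $24$ on $(M,g_B)$. Its apparent poles cancel because the cubic passes through the nine points.
\end{ex}

\begin{rem}
We chose \eqref{eq:C} because of the elementary proof of Theorem \ref{thm:nagata}, and the dimensions are not optimal. The constructions apply equally to the examples of Mukai and Totaro with $n=9$ and $k=3$, see \cite{Totaro}. We do not know the smallest dimension in which finite generation fails. Our compact examples are not constructed as naturally reductive spaces, and the spaces of Theorem \ref{thm:nr} are not compact. So we leave the question undecided for compact naturally reductive spaces.
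\end{rem}

\end{document}
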